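\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Oo}{\mathcal O}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\dv}{div}

\title{Symmetric squares of curves and the irregularity of\\
surfaces in $\PP^4$ without irrational pencils}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the absence of irrational pencils puts no restriction on the
irregularity of a smooth complex surface in $\PP^4$. For every $g\geq2$ we
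construct such a surface of degree $2g^2+2g+1$ whose Albanese variety is simple
of dimension $g$ and whose Albanese map is birational onto its image
(Theorem~\ref{t:main}). Thus the conjectured bound $q\leq2$ fails, and no other
bound holds, even for minimal surfaces of general type with no irrational pencil.

The surfaces are cyclic \'etale covers of symmetric squares of hyperelliptic
curves. Their Chern slopes $K^2/\chi$ tend to $8$. The first of them is a
non-minimal abelian surface of degree $13$.
\end{abstract}

\section{Introduction}

By a theorem of Barth, \cite{Ba}, a smooth subvariety of $\PP^N$ of dimension
greater than $N/2$ carries no non-zero holomorphic $1$-form. Surfaces in $\PP^4$
lie just outside this range, and some of them are irregular. The examples in the
literature are few: the quintic elliptic scrolls, the abelian surfaces of Horrocks
and Mumford, \cite{HM}, the bielliptic and non-minimal abelian surfaces described
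in \cite{ADHPR}, the conic bundles of \cite{ADS}, the elliptic surfaces of
\cite{AR}, and the inverse images of all these under finite self-maps of $\PP^4$.
Each has irregularity $q\leq2$, and an old conjecture predicts the same for every
smooth surface in $\PP^4$; see \cite[\S1]{NR1}.

Naie and Reider approached the conjecture through surfaces with no irrational
pencil. They proved in \cite[Theorem 5.1]{NR1} that a minimal surface of general
type in this class has $q\leq3$, once its degree is large with respect to its
Chern numbers. In \cite{NR2} they obtained the same bound for minimal surfaces of
Albanese dimension $2$ lying on a hypersurface of degree at most $5$. These results
leave open whether the irregularity of surfaces without irrational pencils is
bounded unconditionally. We show that it takes every value $g\geq2$.

\begin{thm}\label{t:main}
For every integer $g\geq2$ there is a smooth connected surface $X\subset\PP^4$ of
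degree $n=2g^2+2g+1$ with the following properties.
\begin{enumerate}
\item[(i)] $q(X)=g$ and $\pi_1(X)\cong\ZZ^{2g}$.
\item[(ii)] The Albanese map of $X$ contracts $n$ disjoint lines and is an
embedding on their complement.
\item[(iii)] $\Alb(X)$ is simple, and $X$ has no irrational pencil.
\item[(iv)] $X$ is minimal of general type if $g\geq3$, and $K_X$ is ample if
$g\geq4$. If $g=2$, then $X$ is an abelian surface blown up at $13$ points.
\end{enumerate}
\end{thm}

The surfaces are explicit, and the theorem rests on the following embedding
result.

\begin{pro}\label{p:embedding}
Let $g\geq1$ and $n=2g^2+2g+1$. For all but three values of $\lambda\in\CC$, the
equation
\begin{equation}\label{eq:curve}
  y^2=\big(x^g-\lambda(x-1)^g\big)^2+4\lambda\,x^{g+1}(x-1)^g
\end{equation}
defines a smooth affine curve whose smooth completion $C$ has genus $g$, and the
following holds. Let $p_0,\dots,p_4$ be the points of $C$ over $x=\infty,0,1$, and
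let $D_i=p_i+C$ be the corresponding curves on the symmetric square $C^{(2)}$.
Then there are a connected cyclic \'etale cover $\pi:X\to C^{(2)}$ of degree $n$
and a closed embedding $X\hookrightarrow\PP^4$ for which the divisors $\pi^*D_i$
are the sections by the five coordinate hyperplanes.
\end{pro}

The degree $n$ is dictated by the double point formula. Suppose that an \'etale
cover of degree $n$ of the symmetric square of some curve $C$ of genus $g$ is
embedded in $\PP^4$ by the pull-back of the class of $p+C$. The formula then
reduces to $n=2g^2+2g+1$ (Remark~\ref{r:double}). This is the number of points
$(a,b)\in\ZZ^2$ with $|a|+|b|\leq g$, a set whose translates under a suitable
lattice tile $\ZZ^2$; the tiling is the perfect Lee code of Golomb and Welch,
\cite{GW}. It suggests looking for a hyperelliptic curve with two points whose
relations in the Jacobian form exactly that lattice.

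Hyperelliptic curves with torsion of this order are familiar in arithmetic.
Following work of Flynn, \cite{Fl}, Lepr\'evost constructed in \cite{Le}
one-parameter families of hyperelliptic Jacobians with a rational point of order
$2g^2+2g+1$. The curves \eqref{eq:curve} come from the same device, that of
writing a polynomial in two ways as a square plus a monomial in $x$ and $x-1$, and
we claim no novelty for them or for their torsion. What is new is the embedding.

Its proof goes along the torus orbits of $\PP^4$. The Galois group of $\pi$ acts
diagonally, and the invariant Laurent monomials restrict on $X$ to the functions
\[
  p+p'\longmapsto h(p)\,h(p'),
\]
where $h$ is a unit on $C\setminus\{p_0,\dots,p_4\}$. So one has to know that these
{\it norms} separate points and tangent vectors. The curve has a plane model with
coordinates $s,t$ in which all of
\[
  s,\quad 1+s,\quad t,\quad 1+t,\quad s+t+st
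\]
are units, and the norms of these functions generate all symmetric polynomials in
two points of the plane.

\bigskip

The construction also bears on the geography of surfaces in $\PP^4$.

\begin{thm}\label{t:geography}
{\rm 1)} For every $g\geq2$, there are smooth surfaces in $\PP^4$ of arbitrarily
large degree with irregularity $g$, ample canonical divisor, Albanese dimension
$2$, and no irrational pencil.

{\rm 2)} For every $g\geq3$, there is a smooth minimal surface of general type
$X\subset\PP^4$ with
\[
  \frac{K_X^2}{\chi(\Oo_X)}=8-\frac{2}{g-2}.
\]
\end{thm}

By 1), the conjecture cannot be repaired by discarding finitely many families.
Part 2) relates to the second result of \cite{NR1} on $\PP^4$, Theorem 5.5 there,
which gives $c_2/K^2>1/2$ when the degree is large with respect to the Chern
numbers. It shows that for no $\varepsilon>0$ does $c_2/K^2\geq1/2+\varepsilon$
hold for all but finitely many families of minimal surfaces of general type in
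$\PP^4$. There is no conflict with the theorems of \cite{NR1}, since in our
examples $\chi$ grows with the degree.

\bigskip

The small values of $g$ deserve a comment. For $g=1$,
Proposition~\ref{p:embedding} gives the quintic elliptic scroll. For $g=2$ it gives
a non-minimal abelian surface of degree $13$, whereas the abelian surfaces listed
in \cite{DP,ADHPR,AR} have degree $10$ or $15$. For $g=3$ the surface has degree
$25$, satisfies $K^2=6\chi$, and is birational to a divisor in an abelian
threefold. Divisors in abelian threefolds were singled out in \cite[\S5]{NR1} as a
possible source of surfaces with $q=3$.

Two questions remain untouched. The surfaces of Theorem~\ref{t:main} have negative
index, and we do not know whether $\PP^4$ contains a surface of general type with
$K^2\geq8\chi$. Also, $K_X$ differs numerically from a multiple of the hyperplane
class by the sum of the $n$ lines, so $X$ is not the zero locus of a section of a
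rank $2$ bundle. We do not know whether the irregularity of subcanonical surfaces
in $\PP^4$ is bounded.

\bigskip

In \S2 we determine the units of the curve \eqref{eq:curve}, and in \S3 we study
their norms. Proposition~\ref{p:embedding} and Theorem~\ref{t:main} are proved in
\S4, and Theorem~\ref{t:geography} in \S5.

\paragraph{Notation and conventions.}
The ground field is $\CC$. Throughout, $g\geq1$ is an integer and
$n=g^2+(g+1)^2$.

An irrational pencil on a surface is a surjective morphism onto a smooth projective
curve of genus at least $1$. Numerical equivalence is denoted by $\equiv$.

A unit on a variety is an invertible regular function. A set of regular functions
on a smooth variety is called {\it separating} if it separates points and if the
differentials of its members span the cotangent space at every point.

$M=\{m\in\ZZ^5\mid m_0+\dots+m_4=0\}$, and $e_0,\dots,e_4$ is the standard basis
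of $\ZZ^5$.

\section{The curve $C$ and its units}

For $\lambda\in\CC^*$, set $\alpha=x^g$ and $\beta=\lambda(x-1)^g$. The right hand
side of \eqref{eq:curve} is
\begin{equation}\label{eq:f}
  f_\lambda=(\alpha-\beta)^2+4x\alpha\beta=(\alpha+\beta)^2+4(x-1)\alpha\beta .
\end{equation}
It has degree $2g+1$, and $f_\lambda(0)=\lambda^2$, $f_\lambda(1)=1$.

\begin{lem}\label{l:roots}
{\rm 1)} There are real numbers $\lambda_-<0<\lambda_+$ such that $f_\lambda$ has
simple roots whenever $\lambda\notin\{0,\lambda_-,\lambda_+\}$.

{\rm 2)} If $\lambda$ is an indeterminate, the Galois group of $f_\lambda$ over
$\QQ(\lambda)$ is the symmetric group $\mathfrak S_{2g+1}$.
\end{lem}

\begin{proof}
Consider the rational function
\[
  R(\rho)=\rho\,\Big(\frac{1-\rho}{1+\rho}\Big)^{2g},
  \qquad\text{for which}\qquad
  \frac{R'}{R}=\frac{1-4g\rho-\rho^2}{\rho\,(1-\rho^2)}.
\]
It has degree $2g+1$. Away from its zeros and poles it has two critical points,
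$\rho_\pm=-2g\pm\sqrt{4g^2+1}$, both simple. The critical values
$\lambda_\pm=R(\rho_\pm)$ have the same signs as $\rho_\pm$.

Let $\rho$ be a solution of $R(\rho)=\lambda$, so that $\rho\neq0,\pm1,\infty$. Put
\[
  x=-\frac{(1-\rho)^2}{4\rho},\qquad\text{that is,}\qquad
  x-1=-\frac{(1+\rho)^2}{4\rho}.
\]
Then $\beta(x)/\alpha(x)=\rho$, and
$f_\lambda(x)/\alpha(x)^2=(1-\rho)^2+4x\rho=0$. Thus $\rho\mapsto x$ injects
$R^{-1}(\lambda)$ into the set of roots of $f_\lambda$. For
$\lambda\notin\{0,\lambda_\pm\}$ the former set has $2g+1$ elements, which
gives 1).

The same formulas identify the Galois group of $f_\lambda$ over $\CC(\lambda)$
with the monodromy group of $R:\PP^1\to\PP^1$. This group is transitive. Its local
monodromy at $0$ is a $2g$-cycle, so it is doubly transitive. Its local monodromy
at $\lambda_+$ is a transposition, since $\lambda_+\neq\lambda_-$. Hence it
contains all transpositions. The Galois group over $\QQ(\lambda)$ contains the one
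over $\CC(\lambda)$, and 2) follows.
\end{proof}

From here on $\lambda\notin\{0,\lambda_\pm\}$, and $C$ is the smooth projective
curve $y^2=f_\lambda(x)$, of genus $g$. Let $\iota$ be the involution
$y\mapsto-y$. There is one point $p_0$ over $x=\infty$, where $x$ and $y$ have
poles of orders $2$ and $2g+1$.

Set $u=(y-\alpha-\beta)/2$. The ring of $C\setminus\{p_0\}$ is generated by $x$
and $u$, and the two expressions in \eqref{eq:f} become
\begin{align}
  u\,(u+\alpha+\beta)&=(x-1)\,\alpha\beta=\lambda\,x^g(x-1)^{g+1},\label{eq:u1}\\
  (u+\alpha)(u+\beta)&=x\,\alpha\beta=\lambda\,x^{g+1}(x-1)^g.\label{eq:u2}
\end{align}
The map $x$ is unramified over $0$ and $1$. In the coordinates $(x,u)$, the four
points over these values are
\[
  p_1=(0,0),\qquad p_2=(0,-\beta(0)),\qquad p_3=(1,0),\qquad p_4=(1,-1).
\]
The polynomials $\alpha\pm\beta$ vanish neither at $0$ nor at $1$. So in each of
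\eqref{eq:u1} and \eqref{eq:u2} the two factors on the left have no common zero,
and we can read off the divisors:
\begin{equation}\label{eq:divisors}
\begin{aligned}
  \dv(x)&=p_1+p_2-2p_0,\\
  \dv(x-1)&=p_3+p_4-2p_0,\\
  \dv(u)&=g\,p_1+(g+1)\,p_3-(2g+1)\,p_0,\\
  \dv(u+\alpha)&=(g+1)\,p_1+g\,p_4-(2g+1)\,p_0,\\
  \dv(u+\beta)&=(g+1)\,p_2+g\,p_3-(2g+1)\,p_0,\\
  \dv(u+\alpha+\beta)&=g\,p_2+(g+1)\,p_4-(2g+1)\,p_0.
\end{aligned}
\end{equation}

Let $\Lambda\subset M$ be the group of those $m$ for which $\sum m_ip_i$ is
principal. For each $m\in\Lambda$, choose a function $h_m$ with this divisor.
Define
\[
  w:\ZZ^5\longrightarrow\ZZ^2,\qquad w(m)=(m_1-m_2,\;m_3-m_4).
\]

\begin{lem}\label{l:lattice}
{\rm 1)} If $m\in\Lambda$ and $w(m)=(a,b)$ satisfies $|a|+|b|\leq2g$, then
$a=b=0$.

{\rm 2)} The group $M/\Lambda$ is cyclic of order $n$. For any $j\neq k$, it is
generated by $e_j-e_k$.
\end{lem}

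\begin{proof}
The restriction of $w$ to $M$ is surjective. Its kernel is generated by the first
two divisors in \eqref{eq:divisors}, hence lies in $\Lambda$. So
$M/\Lambda\cong\ZZ^2/w(\Lambda)$.

In 1), we may change $m$ by an element of this kernel and assume that
\[
  \dv(h_m)=|a|\,p+|b|\,p'-(|a|+|b|)\,p_0,
\]
with $p\in\{p_1,p_2\}$ and $p'\in\{p_3,p_4\}$. A function whose only pole is at
$p_0$, of order at most $2g$, is a polynomial in $x$. Its divisor is therefore
$\iota$-invariant. As $\iota$ exchanges $p_1$ with $p_2$ and $p_3$ with $p_4$, we
get $a=b=0$.

By 1), the $n$ pairs $(a,b)$ with $|a|+|b|\leq g$ are distinct modulo
$w(\Lambda)$. On the other hand, by \eqref{eq:divisors}, $w(\Lambda)$ contains
$(g,g+1)$ and $(g+1,-g)$, which span a sublattice of index $n$. Hence they span
$w(\Lambda)$. The quotient is cyclic because $g$ and $g+1$ are coprime.

Identify $\ZZ^2$ with $\ZZ[\sqrt{-1}]$. Then $w(\Lambda)$ is the ideal generated
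by $g+(g+1)\sqrt{-1}$. The quotient ring has a cyclic additive group, so it is
$\ZZ/n$. The elements $w(e_i)$ are $0,\pm1,\pm\sqrt{-1}$, and the difference of
any two of them divides $2$. Since $n$ is odd, such a difference is invertible in
$\ZZ/n$, and so generates the additive group.
\end{proof}

We shall use the units of the affine curves
\[
  U=C\setminus\{p_0,\dots,p_4\}
  \qquad\text{and}\qquad
  U_i=U\cup\{p_i\},\quad 0\leq i\leq4 .
\]

\begin{lem}\label{l:Ui}
For each $i$, the units of $U_i$ form a separating set on $U_i$.
\end{lem}

\begin{proof}
By \eqref{eq:divisors}, the following functions are units:
\[
\begin{array}{ll}
  x-1,\ u+\alpha+\beta\ \text{ on }U_1,\qquad & x-1,\ u\ \text{ on }U_2,\\[2pt]
  x,\ u+\alpha+\beta\ \text{ on }U_3, & x,\ u\ \text{ on }U_4.
\end{array}
\]
Each pair generates the ring of $C\setminus\{p_0\}$. This settles the cases
$i\neq0$.

On $U_0$ we have the units $1-1/x$ and $1+\alpha/u=(u+\alpha)/u$. It is enough to
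see that $1/x$ and $\alpha/u$ form a separating set. They do so on $U$, where
neither vanishes and where $x$ and $u$ are Laurent monomials in them. The function
$1/x$ vanishes only at $p_0$, so it separates $p_0$ from the other points.
Finally, $\alpha/u$ has order $-2g+(2g+1)=1$ at $p_0$, so it is a local coordinate
there.
\end{proof}

\begin{lem}\label{l:st}
Set $s=u/\alpha$ and $t=u/\beta$. Then $s$, $1+s$, $t$, $1+t$, $x$ and $x-1$ are
units of $U$, and
\[
  x=(1+s)(1+t),\qquad \Oo(U)=\CC[s,t]\Big[\frac1{x(x-1)}\Big].
\]
\end{lem}

\begin{proof}
The first assertion follows from \eqref{eq:divisors}. The formula for $x$ is
\eqref{eq:u2} divided by $\alpha\beta$. Hence the subring $\CC[s,t]$ of $\Oo(U)$
contains $x$ and $u=sx^g$, which gives the last equality.
\end{proof}

\section{The study of the norms on the symmetric square}

Let $S=C^{(2)}$ and let $\varpi:C\times C\to S$ be the quotient map. For $p\in C$
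write $D_p=\{p+p'\mid p'\in C\}$, and abbreviate $D_{p_i}$ to $D_i$.

The map $\varpi$ is \'etale off the diagonal. If $\zeta$ is a local coordinate
centred at $p$, then $\zeta_1+\zeta_2$ and $\zeta_1\zeta_2$ are local coordinates
on $S$ at $2p$, and $D_p$ is the zero locus of the second one. It follows that
$p'\mapsto p+p'$ is an isomorphism of $C$ onto the smooth curve $D_p$. For
$i\neq j$, the curves $D_i$ and $D_j$ meet only at $p_i+p_j$, and transversally.
No point lies on three of the $D_i$.

The {\it norm} of a non-zero rational function $h$ on $C$ is the rational function
on $S$ given by $\Nm(h)(p+p')=h(p)h(p')$. Since
$\varpi^*D_p=\{p\}\times C+C\times\{p\}$, we have
\begin{equation}\label{eq:divnorm}
  \dv\Nm(h_m)=\sum_i m_iD_i\qquad\text{for all }m\in\Lambda.
\end{equation}

For $I\subset\{0,\dots,4\}$ with $|I|\leq2$, define
\begin{align*}
  S_I&=\{\xi\in S\mid \xi\in D_i\text{ if and only if }i\in I\},\\
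  \Lambda_I&=\{m\in\Lambda\mid m_i=0\text{ for all }i\in I\}.
\end{align*}
The $S_I$ are smooth, locally closed, and partition $S$. By \eqref{eq:divnorm},
the function $\Nm(h_m)$ is a unit in a neighbourhood of $S_I$ whenever
$m\in\Lambda_I$.

\begin{pro}\label{p:norms}
For every $I$ with $|I|\leq2$, the restrictions to $S_I$ of the functions
$\Nm(h_m)$, $m\in\Lambda_I$, form a separating set.
\end{pro}

\begin{proof}
If $|I|=2$, then $S_I$ is a point. Two cases remain.

\medskip
{\it First case.} Let $I=\{i\}$. The map $p\mapsto p_i+p$ identifies $U_i$ with
$S_I$. Up to constants, the $h_m$ with $m\in\Lambda_I$ are exactly the units of
$U_i$. The restriction of $\Nm(h_m)$ to $S_I$ is $h_m(p_i)\,h_m$, and
$h_m(p_i)\neq0$. We conclude by Lemma~\ref{l:Ui}.

\medskip
{\it Second case.} Let $I=\emptyset$. Then $S_I$ is the affine variety $U^{(2)}$.
Let $\mathcal A\subset\Oo(U^{(2)})$ be the subalgebra generated by the norms of
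the units of $U$. We show that $\mathcal A=\Oo(U^{(2)})$.

Use subscripts $1$ and $2$ for functions on the two factors of $U\times U$. By
Lemma~\ref{l:st}, the algebra $\mathcal A$ contains
\begin{align*}
  s_1s_2&=\Nm(s), & \sigma:=s_1+s_2&=\Nm(1+s)-\Nm(s)-1,\\
  t_1t_2&=\Nm(t), & \tau:=t_1+t_2&=\Nm(1+t)-\Nm(t)-1,
\end{align*}
as well as $x_1+x_2=\Nm(x)-\Nm(x-1)+1$. Since $x=1+s+t+st$, it also contains
\[
  s_1t_1+s_2t_2=x_1+x_2-2-\sigma-\tau .
\]
Put $\delta=s_1-s_2$ and $\epsilon=t_1-t_2$. The exchange of the factors fixes
$\sigma,\tau$ and changes the signs of $\delta,\epsilon$. So every polynomial in
$s_1,t_1,s_2,t_2$ which is symmetric in the two subscripts is a polynomial in
$\sigma$, $\tau$ and
\[
  \delta^2=\sigma^2-4s_1s_2,\qquad
  \epsilon^2=\tau^2-4t_1t_2,\qquad
  \delta\epsilon=2(s_1t_1+s_2t_2)-\sigma\tau .
\]
It therefore belongs to $\mathcal A$.

Now let $F\in\Oo(U^{(2)})$. By Lemma~\ref{l:st}, for $k$ large the function
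$\Nm(x(x-1))^kF$ is given on $U\times U$ by a polynomial in $s_1,t_1,s_2,t_2$.
After averaging, this polynomial is symmetric, so the function lies in
$\mathcal A$. As $\Nm(x(x-1))^{-k}$ is the norm of a unit, $F\in\mathcal A$.
\end{proof}

We also record the standard numerical properties of $S$. Let $D$ be the numerical
class of the curves $D_p$, and let $\Gamma=\{p+\iota p\mid p\in C\}\cong\PP^1$.

\begin{lem}\label{l:numS}
The class $D$ is ample, and
\[
  D^2=D\cdot\Gamma=1,\qquad \Gamma^2=1-g,\qquad K_S\equiv(2g-4)D+\Gamma .
\]
Consequently $K_S\cdot D=2g-3$, $K_S\cdot\Gamma=g-3$, and
\[
  K_S^2=(g-1)(4g-9),\quad c_2(S)=(g-1)(2g-3),\quad
  \chi(\Oo_S)=\frac{(g-1)(g-2)}2 .
\]
\end{lem}

\begin{proof}
Let $F_1,F_2$ be the classes of the fibres of $C\times C$, let $\Delta$ be the
diagonal, and let $\Delta'$ be the graph of $\iota$. Then $\varpi^*D\equiv F_1+F_2$
is ample, and $\varpi^*\Gamma=\Delta'$ has self-intersection $2-2g$. This gives
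$D^2$, $D\cdot\Gamma$ and $\Gamma^2$.

The divisor $\Delta+\Delta'$ is the pull-back of the diagonal of
$\PP^1\times\PP^1$, so $\Delta+\Delta'\equiv2(F_1+F_2)$. By the ramification
formula,
\[
  \varpi^*K_S\equiv(2g-2)(F_1+F_2)-\Delta\equiv(2g-4)(F_1+F_2)+\Delta'.
\]
The topological Euler characteristic of $S$ is $\frac12\big((2-2g)^2+(2-2g)\big)$,
and $\chi(\Oo_S)$ is obtained from Noether's formula.
\end{proof}

\section{The proof of Theorem~\ref{t:main}}

We first construct the surface and its embedding.

\begin{proof}[Proof of Proposition~\ref{p:embedding}]
The three excluded values of $\lambda$ are those of Lemma~\ref{l:roots}.

\medskip
{\it Step 1. The cover.} Consider the homomorphism $M\to\Pic(S)$ which sends $m$
to the class of $\sum m_iD_i$. By \eqref{eq:divnorm}, its kernel contains
$\Lambda$. For $p\in U$, the restriction of $\sum m_iD_i$ to $D_p\cong C$ is
$\sum m_ip_i$, so the kernel is exactly $\Lambda$. By Lemma~\ref{l:lattice}, the
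image is a cyclic group of order $n$. A generator of this group defines a connected
\'etale cover
\[
  \pi:X\longrightarrow S,
\]
with cyclic Galois group $G$ of order $n$, on which the whole group becomes
trivial. The surface $X$ is smooth and projective, and the five divisors
$\pi^*D_i$ belong to one linear system $|H|$.

Choose $z_i\in H^0(X,\Oo_X(H))$ with divisor $\pi^*D_i$. At most two of these
sections vanish at any point, so they define a morphism
\[
  \varphi=(z_0:\dots:z_4):X\longrightarrow\PP^4 .
\]

\medskip
{\it Step 2. The action of $G$.} For $m\in M$, the rational function
$z^m=\prod z_i^{m_i}$ has the $G$-invariant divisor $\pi^*(\sum m_iD_i)$. Hence
there is a character $\theta_m$ of $G$ with
$z^m\circ\gamma=\theta_m(\gamma)z^m$ for all $\gamma\in G$. If $\theta_m$ is
trivial, then $z^m$ descends to $S$, so $\sum m_iD_i$ is principal and
$m\in\Lambda$. Conversely, comparing divisors gives
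\begin{equation}\label{eq:monomial}
  z^m=c_m\,\pi^*\Nm(h_m),\qquad c_m\in\CC^*,\qquad\text{for all }m\in\Lambda .
\end{equation}
Thus $m\mapsto\theta_m$ embeds $M/\Lambda$ into the character group of $G$. Both
groups have order $n$, so this is an isomorphism. By Lemma~\ref{l:lattice}, 2),
\begin{equation}\label{eq:faithful}
  G\text{ acts on }z_j/z_k\text{ through a faithful character whenever }j\neq k .
\end{equation}

\medskip
{\it Step 3. The map $\varphi$ is injective.} Suppose that
$\varphi(a)=\varphi(b)$, and let $I$ be the set of indices of the vanishing
coordinates of this point. Then $|I|\leq2$, and both $\pi(a)$ and $\pi(b)$ lie in
$S_I$. For $m\in\Lambda_I$, the function $z^m$ is the pull-back of a rational
function on $\PP^4$ which is regular at $\varphi(a)$. So it takes the same value at
$a$ and at $b$. By \eqref{eq:monomial} and Proposition~\ref{p:norms},
$\pi(a)=\pi(b)$.

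Hence $b=\gamma a$ for some $\gamma\in G$. Choose distinct indices $j,k\notin I$.
The function $z_j/z_k$ takes the same finite non-zero value at $a$ and at
$\gamma a$. By \eqref{eq:faithful}, $\gamma$ is the identity, and $a=b$.

\medskip
{\it Step 4. The differential of $\varphi$ is injective.} Let $v$ be a tangent
vector at $a\in X$ with $d\varphi(v)=0$. Define $I$ as before and fix $k\notin I$.
For $i\in I$, the function $z_i/z_k$ is a local equation of $\pi^*D_i$ at $a$, and
its differential annihilates $v$. So $d\pi(v)$ is tangent to each $D_i$ with
$i\in I$. These curves are smooth and transversal, so $d\pi(v)$ is tangent to
$S_I$.

For $m\in\Lambda_I$, the differential of $z^m$ annihilates $v$ as well. By
\eqref{eq:monomial} and Proposition~\ref{p:norms}, $d\pi(v)=0$. Since $\pi$ is
\'etale, $v=0$.

As $X$ is projective, Steps 3 and 4 show that $\varphi$ is a closed embedding.
\end{proof}

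We identify $X$ with its image. Since $H\equiv\pi^*D$ and $K_X=\pi^*K_S$,
Lemma~\ref{l:numS} gives
\begin{equation}\label{eq:invariants}
\begin{gathered}
  \deg X=n,\qquad H\cdot K_X=n(2g-3),\\
  K_X^2=n(g-1)(4g-9),\qquad \chi(\Oo_X)=\frac{n(g-1)(g-2)}2 .
\end{gathered}
\end{equation}

\begin{rem}\label{r:double}
A smooth surface of degree $d$ in $\PP^4$ satisfies the double point formula
(\cite[p.~434]{Ha})
\[
  d^2-10d-5H\cdot K-2K^2+12\chi=0 .
\]
Substitute the values \eqref{eq:invariants}, treating $n$ as an unknown. The left
hand side becomes
\[
  n\big(n-10-5(2g-3)-2(g-1)(4g-9)+6(g-1)(g-2)\big)=n\,(n-2g^2-2g-1).
\]
The formula was not used in the proof, so this is an independent check of
Proposition~\ref{p:embedding}.
\end{rem}

To control the Albanese variety we use the following theorem of Zarhin,
\cite[Theorem 2.1]{Za}. {\it Let $k$ be a field of characteristic $0$, and let
$f\in k[x]$ be an irreducible polynomial of degree $r\geq5$ whose Galois group is
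the symmetric or the alternating group on $r$ letters. Then the endomorphism ring
of the Jacobian of $y^2=f(x)$ over an algebraic closure of $k$ is $\ZZ$.}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $g\geq2$, and take $\lambda\notin\{0,\lambda_\pm\}$ transcendental over $\QQ$.
Let $X\subset\PP^4$ be the surface just constructed, and let $J$ be the Jacobian
of $C$. By Lemma~\ref{l:roots}, 2), Zarhin's theorem applies with
$k=\QQ(\lambda)$. Endomorphism rings of abelian varieties do not change under
extensions of algebraically closed fields. Hence $\End(J)=\ZZ$, and $J$ is simple.

\medskip
(i) The Abel--Jacobi map $S\to J$ induces an isomorphism
$\pi_1(S)\cong\pi_1(J)=H_1(C,\ZZ)$; see \cite{Ma}. So $\pi_1(X)$ is a subgroup of
index $n$ in $\ZZ^{2g}$. It follows that $\pi_1(X)\cong\ZZ^{2g}$ and $q(X)=g$.

\medskip
(ii) This subgroup defines an isogeny $A\to J$ of degree $n$ such that
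\begin{equation}\label{eq:fibre}
  X=S\times_JA .
\end{equation}
The projection $X\to A$ induces an isomorphism on $H_1(\,\cdot\,,\ZZ)$, so it is
the Albanese map. The fibres of $S\to J$ are, as schemes, the complete linear
systems of degree $2$ on $C$, and the only one of positive dimension is $\Gamma$.
Thus $S\to J$ contracts $\Gamma$ and embeds $S\setminus\Gamma$. Since
$\Gamma\cong\PP^1$, its inverse image in $X$ is a disjoint union of $n$ copies of
$\Gamma$. Each has degree $D\cdot\Gamma=1$, so it is a line. Now (ii) follows from
\eqref{eq:fibre}.

\medskip
(iii) The variety $A$ is isogenous to $J$, hence simple. An irrational pencil
$X\to B$ would induce a surjection of $A$ onto the non-zero Jacobian of $B$, and
this surjection would be an isogeny. It would map the Albanese image of $X$ onto a
curve. That image is a surface by (ii), a contradiction.

\medskip
(iv) Let $g\geq3$. By Lemma~\ref{l:numS}, $K_S\equiv(2g-4)D+\Gamma$ has positive
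degree on every irreducible curve other than $\Gamma$. Moreover
$K_S\cdot\Gamma=g-3$ and $K_S^2>0$. So $K_S$ is nef and big, and it is ample for
$g\geq4$ by the Nakai--Moishezon criterion. The same holds for $K_X=\pi^*K_S$.

If $g=2$, then $S\to J$ is the blow-up of a point. By \eqref{eq:fibre}, $X\to A$
is the blow-up of the $13$ points above it.
\end{proof}

\begin{rem}
By Hilbert's irreducibility theorem, $f_\lambda$ has Galois group
$\mathfrak S_{2g+1}$ over $\QQ$ for infinitely many rational $\lambda$. The proof
applies to these values too, so the surfaces of Theorem~\ref{t:main} can be chosen
to be defined over number fields.
\end{rem}

\section{The geography of irregular surfaces in $\PP^4$}

By \eqref{eq:invariants}, the surface $X$ has sectional genus $g_H=n(g-1)+1$ and
topological index $K_X^2-8\chi(\Oo_X)=-n(g-1)$. The first cases are the following.
\[
\begin{array}{c|ccccc}
  q & \deg X & g_H & K_X^2 & \chi(\Oo_X) & p_g\\ \hline
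  2 & 13 & 14 & -13 & 0 & 1\\
  3 & 25 & 51 & 150 & 25 & 27\\
  4 & 41 & 124 & 861 & 123 & 126\\
  5 & 61 & 245 & 2684 & 366 & 370
\end{array}
\]

The bounds of \cite{NR1,NR2} are derived from a hypersurface of degree at most $5$
containing the surface. For our surfaces, the least degree of a hypersurface
containing them tends to infinity with $g$.

\begin{lem}
The surface $X$ of Proposition~\ref{p:embedding} lies on no hypersurface of degree
at most $g$.
\end{lem}

\begin{proof}
The group $G$ acts on $\PP^4$ by diagonal matrices and preserves $X$. If a non-zero
form of degree at most $g$ vanishes on $X$, then so does a non-zero $G$-eigenform
$F$ of the same degree. By Step 2 above, the exponent vectors of the monomials of
$F$ are congruent modulo $\Lambda$. Their images $(a,b)$ under $w$ satisfy
$|a|+|b|\leq g$, so they all coincide by Lemma~\ref{l:lattice}, 1). Hence $F$ is a
monomial times a form in $z_0^2$, $z_1z_2$ and $z_3z_4$.

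By \eqref{eq:monomial}, the functions $z_1z_2/z_0^2$ and $z_3z_4/z_0^2$ on $X$ are
non-zero constant multiples of $x_1x_2$ and $(x_1-1)(x_2-1)$. These are
algebraically independent, so $F$ cannot vanish on $X$.
\end{proof}

The first part of Theorem~\ref{t:geography} uses the classical operation of
pulling back by a finite self-map of $\PP^4$, as in \cite{ADHPR}.

\begin{proof}[Proof of Theorem~\ref{t:geography}]
Let $X$ be as in the proof of Theorem~\ref{t:main}. For $g\geq3$ it is minimal of
general type, and \eqref{eq:invariants} gives
\[
  \frac{K_X^2}{\chi(\Oo_X)}=\frac{2(4g-9)}{g-2}=8-\frac2{g-2}.
\]
This proves 2).

For 1), fix $r\geq2$. Let $\psi:\PP^4\to\PP^4$ be the map raising each coordinate
to the $r$-th power, followed by a general projective transformation. By Kleiman's
transversality theorem, \cite{Kl}, the scheme $Y=\psi^{-1}(X)$ is smooth of pure
dimension $2$. It is connected, because any two surfaces in $\PP^4$ meet, and its
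degree is $r^2n$.

The sheaf $\psi_*\Oo_{\PP^4}$ is the direct sum of $\Oo_{\PP^4}$ and of line
bundles $\Oo_{\PP^4}(-k_j)$ with $k_j>0$, as one sees by sorting monomials
according to their exponents modulo $r$. Restricting to $X$ and applying Kodaira
vanishing, we find
\[
  q(Y)=q(X)+\sum_j h^1(X,\Oo_X(-k_jH))=g .
\]
So the surjection $\Alb(Y)\to\Alb(X)$ is an isogeny, and $\Alb(Y)$ is simple. The
Albanese image of $Y$ maps onto that of $X$, hence it is a surface. The argument
for Theorem~\ref{t:main}, (iii), now shows that $Y$ has no irrational pencil.

The normal bundle of $Y$ is the pull-back of the normal bundle of $X$, whose
determinant is $\Oo_X(K_X+5H)$. The hyperplane class of $Y$ is numerically
$\frac1r\psi^*H$. By adjunction and Lemma~\ref{l:numS},
\[
  K_Y\equiv\psi^*\pi^*L,\qquad\text{where}\qquad
  L=\Big(2g+1-\frac5r\Big)D+\Gamma .
\]
The coefficient of $D$ is positive, and $L\cdot\Gamma=g+2-5/r>0$. So $L$ has
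positive degree on every curve in $S$. In particular $L\cdot D>0$, whence $L^2>0$.
Thus $L$ is ample, and so is its pull-back $K_Y$ under the finite map $Y\to S$.
Letting $r$ grow gives 1).
\end{proof}

\end{document}
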